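\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\m}{\mathfrak m_0}
\newcommand{\MF}{\operatorname{MF}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}

\title{Floer cohomology and prime Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Fukaya category of a Fano threefold with $b_2=1$ and $b_3>0$ has a distinguished summand. We compute it for the prime Fano threefolds of degrees $10$ to $18$, obtaining symplectic counterparts of Kuznetsov's equivalences and of his Fano threefold conjecture. The summand is the Fukaya category of a surface exactly when the general threefold in the family is rational.
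\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Two questions}
Smith \cite{Sm} proved that the Fukaya category of an intersection of two quadrics in $\bP^{2g+1}$ has that of a genus $g$ surface $\Sigma_g$ as a summand. When $g=2$ this concerns one of the seventeen families of Fano threefolds of Picard rank one. It raises two questions about the others.

\begin{itemize}
\item Kuznetsov found curves of genus $7$, $3$ and $2$ in the derived categories of three further families \cite{Ku05,Ku06}. He also conjectured that threefolds of index one and two pair up, with the same non-trivial component of the derived category \cite{Ku09}. Do these relations hold in symplectic topology?
\item Smith's threefold is rational, and its curve is the centre of a blow-up. Katzarkov and his collaborators have proposed that Fukaya categories should see birational geometry in general \cite{KKOY}. Does the Fukaya category of a Fano threefold decide whether it is rational?
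\end{itemize}
We address both in Picard rank one.

\subsection{The theorem}
Thirteen of the seventeen families have $b_3>0$ \cite{IP}. They are the threefolds $Y_d$ of index two and degree $1\le d\le4$, and the prime Fano threefolds $X_2,X_4,\dots,X_{18}$, indexed by $(-K)^3$. For instance $Y_2$ is the quartic double solid, $Y_3$ the cubic, $Y_4$ the intersection of two quadrics, and $X_{10}$ the Gushel--Mukai threefold. Each family determines a monotone symplectic manifold $X$.

Quantum multiplication by $c_1$ on $H^{ev}(X)$ has exactly one repeated eigenvalue $\lambda$. We write $\K(X)=\F(X;\lambda)$ for the corresponding summand of the monotone Fukaya category, which is $\Z_2$-graded and linear over $\C$. For $g\ge2$, $\F(\Sigma_g)$ denotes the balanced Fukaya category.

A $\Z_2$-graded $A_\infty$-category $\B$ has rescalings $\B^{(c)}$, $c\in\C^*$, with operations $c^{k-2}\mu^k$. We write $\B\sim\B'$ if $\B'$ is Morita equivalent to a rescaling of $\B$. Rescaling does not alter the associated two-periodic $\Z$-graded category. So $\B\sim\B'$ implies that $D^\pi\B$ and $D^\pi\B'$ are equivalent $\C$-linear triangulated categories.

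For $d=1,2,3$, let $(a_0,\dots,a_4)$ be $(6,6,6,3,2)$, $(4,4,4,4,2)$, $(3,3,3,3,3)$ respectively. Let $\MF_d$ be the category of $G$-equivariant matrix factorisations over $\C[[x_0,\dots,x_4]]$ of
\begin{equation}\label{eq:W}
W_d=\sum x_i^{a_i}+\prod x_i^{a_i-2},\qquad G=\Big\{(t_i):t_i^{a_i}=1,\ \prod t_i=1\Big\}.
\end{equation}

\begin{Theorem}\label{thm:main}
There are equivalences
\begin{gather*}
\K(X_{12})\sim\F(\Sigma_7),\qquad \K(X_{16})\sim\F(\Sigma_3),\qquad \K(X_{18})\sim\K(Y_4)\sim\F(\Sigma_2),\\
\K(X_{14})\sim\K(Y_3)\sim\MF_3,\qquad \K(X_{10})\sim\K(Y_2)\sim\MF_2,\qquad \K(Y_1)\sim\MF_1.
\end{gather*}
In each case $\K(X)$ is split-generated by Lagrangian spheres, and the closed-open map $QH^*(X;\lambda)\to HH^*(\K(X))$ is an isomorphism.
\end{Theorem}

The description of $\K(Y_4)$ is Smith's, and Sheridan \cite{Sh} proved homological mirror symmetry for Fano hypersurfaces, among them $Y_3$. The main content of Theorem \ref{thm:main} is the five prime threefolds, none of which is a complete intersection in projective space.

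Kuznetsov's conjecture pairs $X_{4d+2}$ with $Y_d$. For coherent sheaves it is false when $d=2$ \cite{Zh,BP}, although the two categories are deformation equivalent \cite{BP,KS}. Theorem \ref{thm:main} proves its symplectic form for $d=2,3,4$. (When $d=1$ the Betti numbers differ, and when $d=5$ there is no odd cohomology.)

\subsection{Rationality}
The following is a symplectic analogue of the Clemens--Griffiths criterion, together with its converse.

\begin{Theorem}\label{thm:rational}
Let $X$ be a smooth Fano threefold with $b_2=1$ and $b_3>0$. The general deformation of $X$ is rational if and only if $\K(X)\sim\F(\Sigma_g)$ for some $g\ge2$.
\end{Theorem}

The proof uses the known list of rational families, so it gives no new irrationality statement. The invariant which separates $\MF_d$ from surfaces is a monodromy. Its relevance to rationality was observed for Landau--Ginzburg models by Katzarkov and Przyjalkowski \cite{KP}, and developed for quantum connections in \cite{KKPY}.

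\subsection{Singularities}
Behind Theorem \ref{thm:main} is a uniqueness principle. Fix $a=(a_1,\dots,a_4)$ and put $f_a=\sum x_i^{a_i}$. Let $\mathfrak A_n$ be the path algebra of the linearly oriented $A_n$ quiver modulo paths of length two, placed in degree zero. Set
\[
A=\mathfrak A_{a_1-1}\otimes\dots\otimes\mathfrak A_{a_4-1},\qquad M=A^\vee[-3],\qquad B=A\oplus M,\quad M\cdot M=0.
\]
We regard $B$ as a category whose objects are the vertices. By \cite{FU} and Poincar\'e duality, it is the Floer cohomology algebra of a distinguished basis of vanishing cycles in the Milnor fibre of $f_a$.

A multilinear operation on $B$ has \emph{weight} $w$ if it lowers the number of entries from $M$ by $w$. A \emph{completion of type $a$} is a strictly unital $\Z_2$-graded $A_\infty$-structure
\[
\mu=\mu_B+\alpha_1+\alpha_2+\cdots
\]
on $B$, where $\mu_B$ is the given product and $\alpha_w$ has weight $w$.

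The derivative of rescaling is the \emph{Euler class} $\kappa=[\sum(k-2)\mu^k]\in HH^{ev}$. Call a proper category \emph{rigid} if it is homologically smooth and $HH^{ev}=\C[\kappa]/(\kappa^2)$ with $\kappa\ne0$. This property is Morita invariant.

\begin{Theorem}\label{thm:unique}
Let $a$ be $(3,3,3,3)$, $(4,4,4,2)$, $(6,6,3,2)$, or $(n+1,2,2,2)$ with $n\ge2$. Any two rigid completions $\B,\B'$ of type $a$ satisfy $\B\sim\B'$.
\end{Theorem}

Completions are a version of Seidel's noncommutative divisors \cite{Se17}. Lekili and Ueda \cite{LU} used moduli of $\Z$-graded $A_\infty$-structures on such algebras to compute Fukaya categories of Milnor fibres. In the $\Z_2$-graded setting the moduli space is infinite-dimensional. We do not locate the Fukaya category in it, but show that all its rigid points give the same category.

\subsection{Outline of proof}
There are three ingredients.
\begin{enumerate}
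\item \emph{Generation.} Adapting an argument of Seidel and Smith, we show that a positive relation among Dehn twists makes $\K(X)$ rigid and provides generators. The relation need only hold modulo twists in spheres whose disc count $\m$ differs from $\lambda$.
\item \emph{Degeneration.} We find such relations from singular Fano threefolds with circle actions, or from the moduli of curves when $X=X_{12}$. Our singular prime threefolds are specialisations of non-factorial nodal threefolds from \cite{KS,KuP}. Counting lines through the node shows that its twist can be discarded.
\item \emph{Cyclic cohomology.} A parity calculation shows that any two completions can be joined by a polynomial family. Rigidity makes this family constant near each end.
\end{enumerate}

\begin{Remark}\label{rem:found}
We use the foundations of monotone Fukaya categories and quilts in the form set out in \cite[\S3]{Sm} and \cite[\S2]{Sh}; the statements needed are listed in Section \ref{sec:gen}. Our equivalences come from deformation theory and are not canonical. We do not study the summands for simple eigenvalues, and for $X_2,\dots,X_8$ we prove only Theorem \ref{thm:rational}.
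\end{Remark}

\noindent\emph{Organisation of the paper.} Section \ref{sec:families} describes the model categories and deduces Theorem \ref{thm:rational} from Theorem \ref{thm:main}. Section \ref{sec:fukaya} contains the Floer theory. Section \ref{sec:algebra}, which is purely algebraic, proves Theorem \ref{thm:unique}. Section \ref{sec:geometry} constructs the degenerations and proves Theorem \ref{thm:main}.

\section{The thirteen families}\label{sec:families}

\subsection{Quantum cohomology}\label{sec:QH}
The ring $QH^{ev}(X)$ is generated by $c_1$. With $t=c_1-\lambda$ it is $\C[t]/(P)$, where $P$ is as follows \cite{Go,Pr}; see also \cite[\S10]{BBS}. Here $\delta$ is a non-zero constant.
\[
\begin{array}{c|c|c}
X&\lambda&P\\ \hline
Y_1,Y_2,Y_3,Y_4&0&t^2(t^2-\delta)\\
X_2,X_4,X_6,X_8&-120,-24,-12,-8&t^3(t-\delta)\\
X_{10}&-6&t^2(t^2-44t-16)\\
X_{12}&-5&t^2(t^2-34t+1)\\
X_{14}&-4&t^2(t^2-26t-27)\\
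X_{16}&-4&t^2(t^2-24t+16)\\
X_{18}&-3&t^2(t^2-18t-27)
\end{array}
\]
The generalised eigenspace $QH^*(X;\lambda)$ is thus a local ring. It contains $H^3(X)$, because a summand with odd classes contains a non-zero even nilpotent, namely the product of two dual odd classes.

A Lagrangian sphere $V$ satisfies $c_1*[V]=\m(V)[V]$. If $[V]\ne0$, it is therefore an object of $\K(X)$. This holds whenever $V$ has odd intersection number with another sphere, and then $V$ is a non-zero object.

\subsection{Matrix factorisations}
Let $W$ be an isolated singularity, invariant under a finite diagonal group $G\subset SL_n$. We recall the following from \cite{Dy,PV}. The category $\MF^G(W)$ is smooth and proper. It is split-generated by the twists of the stabilised residue field by characters of $G$. Moreover
\begin{equation}\label{eq:HH}
HH^*(\MF^G(W))=\bigoplus_{h\in G}\big(\operatorname{Jac}(W^h)\otimes\det N_h\big)^G,
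\end{equation}
where $W^h$ is the restriction to the fixed space of $h$, $N_h$ is the normal space, and the $h$-summand has the parity of $\dim N_h$. Rescaling the category amounts to rescaling $W$, so $\kappa$ is a non-zero multiple of $[W]\in\operatorname{Jac}(W)$.

Seidel \cite{Se11} and Efimov \cite{Ef1} proved that $\F(\Sigma_g)\sim\MF^{\Z_{2g+1}}(Q_g)$, where
\[
Q_g=-xyz+x^{2g+1}+y^{2g+1}+z^{2g+1}
\]
and the group acts with weights $(1,1,-2)$.

\begin{Lemma}\label{lem:models}
The categories $\F(\Sigma_g)$ and $\MF_d$ are rigid, and only $h=1$ contributes to $HH^{ev}$. The category $\MF_d$ is Morita equivalent to a completion of type $(a_1,\dots,a_4)$.
\end{Lemma}

\begin{proof}
For $Q_g$, each $h\ne1$ has $\dim N_h=3$. The invariant Jacobian ring has basis $1,xyz$, and $[Q_g]=(\frac3{2g+1}-1)xyz\ne0$.

For $W_d$, the $h$-summand has a monomial basis with exponents $0\le b_i\le a_i-2$ in the fixed variables. Put $b_i=-1$ for the others. Invariance means that there is an integer $k$ with $b_i+1\equiv k \pmod{a_i}$ for all $i$. The moved variables are then those with $a_i\mid k$, and there are $0$, $1$ or $5$ of them. No element of $G$ moves exactly one variable. If there are none, then $k\equiv\pm1\pmod{a_0}$. So $HH^{ev}$ has basis $1,\prod x_i^{a_i-2}$. Euler's identity shows that $[W_d]$ is a non-zero multiple of the second element, since $\sum(1-2/a_i)\ne1$.

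For the last claim we follow \cite{LU}. Let $\chi_i$ be the character of $x_i$, and twist the residue field by $\chi_1^{j_1}\cdots\chi_4^{j_4}$ with $0\le j_i\le a_i-2$. These objects generate the other twists, because $\C[x_i]/(x_i^{a_i})$ is a perfect module over the hypersurface. Their morphisms form the subspace $B$ of the twisted exterior algebra on the dual variables, with $M$ spanned by the monomials containing $x_0^\vee$.

Apply homological perturbation to the family $W_d(\epsilon x_0,x_1,\dots,x_4)$ over $\C[\epsilon]$. Operations of weight $w$ are multiplied by $\epsilon^w$. Hence $w\ge0$, and the weight zero part is the structure belonging to $f_a$. That structure has a $\Z$-grading with $A$ in degree $0$ and $M$ in degree $3$, so it consists of $\mu_B$ alone.
\end{proof}

\subsection{Rationality}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
The threefolds $Y_4,X_{12},X_{16},X_{18}$ are rational, and the general member of each of the other nine families is not \cite[\S12.2]{IP}. Theorem \ref{thm:main} deals with the first four.

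Suppose that $X$ is one of $X_2,\dots,X_8$ and that $\K(X)\sim\F(\Sigma_g)$. Then $\K(X)$ is smooth, so its Hochschild cohomology is a ring factor of $QH^*(X;\lambda)$, by (F4) below. That ring is local, so $HH^{ev}(\K(X))$ has rank three. This contradicts Lemma \ref{lem:models}.

It remains to distinguish $\MF_d$ from $\F(\Sigma_g)$. The periodic cyclic homology of a $\Z_2$-graded category carries a Morita invariant connection. For $\MF(W)$ it corresponds to the vanishing cohomology of $W$ with its monodromy, up to sign \cite{Ef2}. This monodromy is unchanged by rescaling $W$. In our cases, Lemma \ref{lem:models} shows that the forgetful functor identifies $HP_{odd}(\MF^G(W))$ with the rank two $G$-invariant part.

The singularity $W_d$ is semi-quasihomogeneous, so its monodromy has finite order. The singularity $Q_g$ is a cusp, whose generalised $1$-eigenspace is a single Jordan block of size two. The fixed vector is the class of a torus on which $G$ acts by translations, so $G$ acts trivially on this block. The monodromy on $HP_{odd}(\F(\Sigma_g))$ therefore has infinite order.
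\end{proof}

\section{The Fukaya category}\label{sec:fukaya}

From now on $X$ is one of the nine threefolds in Theorem \ref{thm:main}.

\subsection{Twists and generation}\label{sec:gen}
Write $\tau_V$ for the Dehn twist in a Lagrangian sphere $V$, and $\Gamma(\phi)\subset X^-\times X$ for the graph of $\phi$. We use the following results.

\begin{enumerate}
\item[(F1)] If $\m(V)=\m(L)$, there is an exact triangle $HF(V,L)\otimes V\to L\to\tau_V(L)$ \cite[\S3.3]{Sm}.
\item[(F2)] There is an exact triangle $\phi^{-1}(V)\times V\to\Gamma(\phi)\to\Gamma(\tau_V\phi)$ in the Fukaya category of $X^-\times X$ \cite[\S3.4]{Sm}.\footnote{The $A_\infty$ account in \cite{WW} assumes minimal Maslov number greater than two. We also need Maslov number two, which is the generality of \cite{Sm}. The triangle is that of the surgery cobordism of Mak and Wu \cite{MW}, which here is simply connected and hence monotone.}
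\item[(F3)] Quilts give a functor from that category to $\K(X)$-bimodules. It takes graphs to graph bimodules and products to Yoneda bimodules, and is fully faithful on products of objects of $\K(X)$ \cite{MWW}, \cite[\S3.4]{Sm}.
\item[(F4)] If a full subcategory of $\K(X)$ is smooth, the closed-open map identifies its Hochschild cohomology with a ring factor of $QH^*(X;\lambda)$ \cite{Sa,Ga}. This holds for any closed monotone manifold.
\end{enumerate}

Let $\N\subset\pi_0\Symp(X)$ be the subgroup generated by the twists in all spheres $S$ with $\m(S)\ne\lambda$. It is normal.

\begin{Proposition}\label{prop:gen}
The group $\N$ fixes every object of $\K(X)$ up to isomorphism and shift. Let $V_1,\dots,V_r$ be spheres which are non-zero objects of $\K(X)$, and suppose some non-empty positive word in the $\tau_{V_i}$ lies in $\N$. Then the $V_i$ split-generate $\K(X)$, the closed-open map is an isomorphism, and $\K(X)$ is rigid.
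\end{Proposition}

\begin{proof}
Let $e$ be the unit of $QH^*(X;\lambda)$. Acting through the second factor, it defines an exact projection $L\mapsto eL$ on the split-closed category of $X^-\times X$. If $\m(S)\ne\lambda$, then $e(S'\times S)=0$. So (F2) gives $e\Gamma(\phi)\cong e\Delta$, up to shift, for every $\phi\in\N$, where $\Delta$ is the diagonal. Applying (F3) proves the first claim.

Let $\phi$ be the given word. Composing the maps of (F2) gives a morphism
\[
\sigma:e\Delta\to e\Gamma(\tau_V)\to\cdots\to e\Gamma(\phi)\cong e\Delta,
\]
where $V$ is one of the $V_i$. By (F1), its cone is built from products of spheres lying in the category generated by the $V_i$.

Every $e\Gamma(\psi)$ has endomorphism ring $QH^*(X;\lambda)$, and so is indecomposable. If $\sigma$ were invertible, its first arrow would be a split injection, hence an isomorphism. This would force $e(V\times V)=0$, which is false. Thus $\sigma$ is nilpotent, and $e\Delta$ is a summand of the cone of some power of $\sigma$. By (F3), the diagonal bimodule of $\K(X)$ is split-generated by the Yoneda bimodules of the $V_i$. So the $V_i$ split-generate and $\K(X)$ is smooth. Since $QH^*(X;\lambda)$ is local, (F4) shows that the closed-open map is an isomorphism.

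It remains to identify $\kappa$; this is the usual divisor axiom argument. Choose a cycle $D$ dual to $2c_1$ and disjoint from the spheres, and grade the spheres in its complement. A rigid polygon $u$ with inputs $x_1,\dots,x_k$ and output $x_0$ satisfies
\[
u\cdot D=2-k+\textstyle\sum_{i\ge1}|x_i|-|x_0|
\]
by the index formula \cite[\S3.5]{Sm}. The closed-open image of $D$ counts $u$ with this multiplicity, and has constant term $2\lambda$. The terms $|x_i|$ contribute the coboundary of the grading operator. Hence $2(c_1-\lambda)\mapsto-\kappa$, and rigidity follows from the table in Section \ref{sec:QH}.
\end{proof}

\begin{Lemma}\label{lem:twist}
Let $V,W\subset X$ be Lagrangian spheres meeting transversely once. If a sphere $V'$ has $\tau_{V'}\equiv\tau_V$ modulo $\N$, then $V'\cong V$ in $\K(X)$ up to shift.
\end{Lemma}

\begin{proof}
We ignore shifts. Put $W'=\tau_V(W)\cong\tau_{V'}(W)$. The group $HF(W,W')$ has rank one, so $W\not\cong W'$. Hence $V'$ is a non-zero object of $\K(X)$, and is indecomposable. Both $V$ and $HF(V',W)\otimes V'$ are cones of morphisms $W\to W'$. If either morphism vanished, the Krull--Schmidt theorem would give $W\cong W'$. So the morphisms are proportional, and the cones agree.
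\end{proof}

\subsection{Configurations of spheres}
An \emph{$A_n$-chain} is a sequence of $n\ge2$ Lagrangian spheres with $HF(V_i,V_j)$ of rank one for $|i-j|=1$ and zero for $|i-j|>1$.

\begin{Lemma}\label{lem:chain}
An $A_n$-chain in $\K(X)$ or $\F(\Sigma_g)$ defines a completion of type $(n+1,2,2,2)$.
\end{Lemma}

\begin{proof}
Take a strictly unital minimal model, and shift the objects so that the morphisms $V_i\to V_{i+1}$ are even. These and the units span $A$. The odd morphisms span $M$, which Poincar\'e duality identifies with the dual bimodule.

Consider $\mu^k$, $k\ge2$, on inputs other than units. If all of them lie in $A$, the output lies in $HF(V_i,V_{i+k})=0$. If exactly one lies in $M$, the output lies in $HF(V_i,V_j)$ with $j-i\ge k-2$, and can belong to $M$ only when $k=2$. So every operation other than $\mu_B$ has positive weight.
\end{proof}

\begin{Lemma}\label{lem:milnor}
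Suppose $X$ contains a Milnor fibre $U$ of $f_a$ as a Liouville subdomain, with $a$ as in Theorem \ref{thm:unique}. Then a distinguished basis of vanishing cycles defines a completion of type $a$ in $\K(X)$.
\end{Lemma}

\begin{proof}
The spheres are non-zero objects of $\K(X)$, by Section \ref{sec:QH}. Grade them in $U$, so that their Floer algebra in $U$ is $B$. Since $U$ is $2$-connected, a polygon $u$ with boundary in $U$ has a Chern number $c(u)$, and contributes to $\mu^k$ in degree $2-k-2c(u)$.

Take almost complex structures of contact type along $\partial U$, and Hamiltonian perturbations supported in $U$. By monotonicity and the integrated maximum principle, a polygon which leaves $U$ has $c(u)>0$. Weighting by $q^{c(u)}$ therefore gives a graded deformation over $\C[q]$ of the category computed in $U$. Transfer it to $B[q]$ by homological perturbation. The differential vanishes, since morphism spaces between distinct objects have rank at most one and no object is zero. We may then make the structure strictly unital.

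An operation of weight $w$ has degree $-3w$, so $3w=k-2+2c(u)$. This is positive except for $\mu_B$. Now set $q=1$.
\end{proof}

\subsection{Discs on a vanishing cycle}
By a \emph{line} in a Gorenstein Fano threefold we mean an irreducible curve of anticanonical degree one.

\begin{Lemma}\label{lem:discs}
Let $Z$ be a Fano threefold whose only singularity is a node $q$, and let $\tilde Z$ be its blow-up at $q$, with exceptional quadric $E$. Suppose exactly $n$ lines pass through $q$. Suppose their proper transforms are smooth rational curves with normal bundle $\mathcal O(-1)^{\oplus2}$, each meeting $E$ transversely once. Then the vanishing cycle $S$ in a smoothing of $Z$ has $|\m(S)|\le n$.
\end{Lemma}

\begin{proof}
By \cite{Na} there is a smoothing with local equation $\sum_1^4z_i^2=t$. Put $t=s^2$ and blow up the origin. The resulting total space is smooth, with central fibre $\tilde Z\cup_EQ$, where $Q=\{\sum z_i^2=s^2\}\subset\bP^4$. Choose a K\"ahler form which is monotone on the general fibre and is the standard blow-up form near $Q$. The spheres $S_s=s\cdot S^3$ are then Lagrangian, and converge to the real locus $S_0\subset Q\setminus E$.

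Fix a generic $x\in S^3$. Consider a Gromov limit, as $s\to0$, of stable discs of Maslov index two whose boundary lies on $S_s$ and passes through $sx$. Its image in $Z$ is one of the $n$ lines. Let $y\in E$ be the point on the proper transform of that line.

The limit has intersection number zero with the divisor $\tilde Z$. The line contributes $-1$. Each non-constant component in $Q$ contributes its intersection number with $E$, which is positive because $E$ is ample and $S_0$ is exact in $Q\setminus E$. So there is just one further non-constant component, of degree one, passing through $x$ and $y$. For generic $x$ no projective line in $Q$ joins these points. The component is therefore a disc. By reflection it is the half containing $y$ of the unique conic through $x,y,\bar y$.

This leaves exactly $n$ broken discs. They are regular, with the point and matching conditions imposed. Indeed the line has normal bundle $\mathcal O(-1)^{\oplus2}$, and so does the conic after twisting by $-x-y-\bar y$. The gluing theorem for a transverse node on the double locus \cite{LR,IoP} is local near $y$, away from the boundary condition. It gives exactly one regular disc near each broken one for small $s$. Hence $\m(S)$ is a sum of $n$ signs.
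\end{proof}

\section{From the singularity to the category}\label{sec:algebra}

Fix $a$ as in Theorem \ref{thm:unique}. Hochschild cochains are normalised, unadorned tensor products of morphism spaces are over the span of the units, and tensor products over $A$ are derived. Since $A$ is directed, the cochains on $B$ of a given weight form a finite-dimensional complex.

\subsection{Cyclic cohomology}
The algebra $B$ has a non-degenerate pairing of degree $-3$. A cochain $\phi$ is \emph{cyclic} if $\langle\phi(x_k,\dots,x_1),x_0\rangle$ is invariant under rotation, with the Koszul signs of $B[1]$. Cyclic cochains are closed under the Hochschild differential $\partial$ and the Gerstenhaber bracket. Write $\mathfrak c_w$ for those of weight $w$, and let $N$ be the least common multiple of the $a_i$.

\begin{Lemma}\label{lem:cyclic}
For $w\ge1$, $H^{odd}(\mathfrak c_w)=0$, and every even Hochschild class of weight $w$ has a cyclic representative. There is an even cocycle $\zeta_N\in\mathfrak c_N$ whose component with output in $A$ is a quasi-isomorphism of bimodules $M[1]^{\otimes_AN}\to A$.
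\end{Lemma}

\begin{proof}
Put $k=w+1$. The complex $\mathfrak c_w$ is dual to the complex of cyclic words having $k$ letters from $M[1]=A^\vee[-2]$, and this duality preserves parity. So $H^*(\mathfrak c_w)$ is dual to the $\Z_k$-coinvariants of
\[
H_k=HH_*\big(A,(A^\vee)^{\otimes_Ak}\big).
\]
Let $J=\{i:a_i\mid k\}$. We first show that $H_k$ lies in a single degree, and has rank one if $J=\emptyset$. By the K\"unneth formula we can treat each factor $\mathfrak A_{p-1}$ separately.

Replace this factor by the derived equivalent path algebra, with projectives $P_1\subset\dots\subset P_{p-1}$. Its Serre functor, given by the dual bimodule, is $\theta[1]$. Here $\theta$ is the Auslander--Reiten translation, and $\theta^p\cong[-2]$. If $p\mid k$, we obtain a shift of ordinary Hochschild homology, which lies in degree zero.

Otherwise the $k$-th power of the Serre functor is a shift of $F=\theta^{-r}$ with $0<r<p$, and we must compute the cohomology of
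\[
\bigoplus_i\Hom^*(P_{i+1},FP_i)\longrightarrow\bigoplus_i\Hom^*(P_i,FP_i).
\]
The object $FP_i$ is the interval module $[r+1,r+i]$ if $r+i<p$, and is the interval module $[r+i-p+1,r]$ shifted by one otherwise. The non-zero terms are as follows.
\begin{itemize}
\item If $2r<p$: those with $r\le i<p-r$ on the left, and $r<i<p-r$ on the right.
\item If $2r\ge p$: those with $p-r\le i<r$ on the left, and $p-r\le i\le r$ on the right.
\end{itemize}
They are one-dimensional and of the same degree, and the maps between neighbouring terms are non-zero. In both cases the cohomology has rank one.

Next we take traces. Rotation through $j$ of the $k$ letters permutes the basis of words up to sign. The fixed words are the periodic ones, so its supertrace is $\chi(H_l)$ with $l=\gcd(j,k)$. This Euler characteristic is the trace of the $l$-th power of the Serre functor on $K_0(A)$, namely
\[
\prod_{i=1}^4\ \sum_{\xi^{a_i}=1,\ \xi\ne1}\xi^{\,l}.
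\]
Each factor with $i\notin J$ equals $-1$, and in the others we may replace $l$ by $j$. Averaging over $j$ gives
\[
\chi\big((H_k)_{\Z_k}\big)=(-1)^{|J|}\,\#\Big\{(\xi_i)_{i\in J}:\ \xi_i^{a_i}=1,\ \xi_i\ne1,\ \prod\xi_i=1\Big\}.
\]
For our exponents, $|J|$ is odd only if $|J|=1$ or $J$ consists of three indices with $a_i=2$. The set on the right is then empty. Since $H_k$ lies in one degree, $H^{odd}(\mathfrak c_w)=0$. The second claim follows from Connes' exact sequence $H^{ev}(\mathfrak c_w)\to HH^{ev}(B)_w\to H^{odd}(\mathfrak c_w)$.

Finally take $k=N+1$, so that $J=\emptyset$. Then $H_k$ has rank one, is even, and is $\Z_k$-invariant. Its dual is the space of derived bimodule maps $M[1]^{\otimes_AN}\to A$. As $\theta^{p}\cong[-2]$ in each factor, these two bimodules are isomorphic up to shift. A generator is therefore a quasi-isomorphism.
\end{proof}

Call a completion cyclic if every $\alpha_w$ is cyclic.

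\begin{Lemma}\label{lem:path}
Every completion is isomorphic to a cyclic one. Any two cyclic completions are the fibres at $0$ and $1$ of a cyclic completion over $\C[t]$.
\end{Lemma}

\begin{proof}
The $A_\infty$-equations read
\[
\partial\alpha_w=o_w,\qquad o_w=-\tfrac12\sum_{i+j=w}[\alpha_i,\alpha_j].
\]
If the earlier terms are cyclic and solve their equations, then $o_w$ is an odd cyclic cocycle. By Lemma \ref{lem:cyclic}, there is a linear map $h$ with values in $\mathfrak c_w$ which is right inverse to $\partial$ on such cocycles.

The cocycle $\alpha_w-h(o_w)$ is cyclic up to a coboundary, which a gauge transformation of weight $w$ removes. Only finitely many weights affect operations of a given arity, so induction on $w$ proves the first claim. Cyclic completions are exactly the solutions of $\alpha_w=h(o_w)+z_w$, where the $z_w\in\mathfrak c_w$ are arbitrary even cocycles. Interpolating the $z_w$ linearly proves the second.
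\end{proof}

\subsection{Smoothness}
A generator of a category can cease to generate when it is deformed. The next lemma will prevent this. Let $R=\C[[t]]$.

\begin{Lemma}\label{lem:smooth}
A cyclic completion $\B$ over $R$ has a class $\zeta\in HH^{ev}(\B)$, with zero constant term, whose cone is a perfect bimodule. If $\zeta$ is nilpotent, then $\B$ is smooth over $R$.
\end{Lemma}

\begin{proof}
Extend $\zeta_N$ to a cyclic cocycle $\zeta=\zeta_N+\zeta_{N+1}+\cdots$ for $\B$. The obstructions lie in $H^{odd}(\mathfrak c_w)\otimes R=0$.

Let $T_j$ be the span of the reduced bar words with $j$ letters from $M$. Then $P=\bigoplus_jB\otimes T_j\otimes B$, with coefficients in $R$, is the bar resolution of the diagonal of $\B$. The terms with $j<N$ form a sub-bimodule $P'$, which is perfect since each $T_j$ has finite rank. The bimodule map $P\to\B$ defined by $\zeta$ vanishes on $P'$. It suffices to show that $P/P'\to\B$ is a quasi-isomorphism.

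Filtering by the total number of letters from $M$, we reduce to the algebra $B$ and the map $b\otimes x\otimes b'\mapsto b\,\zeta_N(x)\,b'$. Then $P/P'$ has the subcomplex
\[
A\otimes T_N\otimes B\simeq M[1]^{\otimes_AN}\otimes_AB,
\]
which maps quasi-isomorphically to $B$ by Lemma \ref{lem:cyclic}. Filter the quotient by the number $m>N$ of letters from $M$ outside the last slot. Each graded piece is the cone of
\[
A\otimes T_m\otimes B\longrightarrow M\otimes T_{m-1}\otimes B.
\]
This map is induced by $A\otimes_AM\simeq M$, so the quotient is acyclic.

If $\zeta^r=0$, the diagonal is a summand of the cone of $\zeta^r$, which is perfect.
\end{proof}

\subsection{Uniqueness}

\begin{Proposition}\label{prop:local}
Let $\B$ be a cyclic completion over $R$ whose fibre $\B_0$ at $t=0$ is rigid. Then $\B^{(c)}$ is Morita equivalent over $R$ to $\B_0\otimes R$, for some $c\in1+tR$.
\end{Proposition}

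\begin{proof}
Let $\mu$ denote the structure of $\B_0$. Suppose a possibly curved deformation of $\mu$ is constant modulo $t^m$. Its term of order $m$ is an even cocycle, hence a combination of $1$, $\kappa$ and a coboundary. These are removed by adding a scalar curvature, rescaling, and applying a formal diffeomorphism, which may have a constant term. Scalar curvature is unaffected by normalised formal diffeomorphisms.

Passing to the $t$-adic limit, we obtain $c\in1+tR$, $\varepsilon\in tR$, and an odd endomorphism $b$ of each object, divisible by $t$. They satisfy
\begin{equation}\label{eq:MC}
\sum_k\mu^k(b,\dots,b)=\varepsilon\cdot1,
\end{equation}
and $\B^{(c)}$ is isomorphic to the structure $\B_0^b$ obtained by inserting $b$ into $\mu$ in all possible ways and discarding the curvature.

The $t$-derivative of \eqref{eq:MC} says that $\varepsilon'\cdot1$ is exact in $\B_0^b$. Some morphism complex has rank one, so the unit is not torsion in cohomology. Hence $\varepsilon=0$. There is therefore an $R$-linear category containing both the objects $L$ of $\B_0\otimes R$ and their deformations $(L,b)$, with morphism complexes free of finite rank.

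Insertion of $b$ is an isomorphism of Hochschild complexes which respects products. Thus $HH^{ev}(\B^{(c)})\cong R[\kappa]/(\kappa^2)$. The class $\zeta$ of the cyclic completion $\B^{(c)}$ accordingly satisfies $(\zeta-\rho)^2=0$ for some $\rho\in R$. Taking constant terms gives $\rho^2\cdot1=0$, so $\rho=0$. By Lemma \ref{lem:smooth}, $\B_0^b$ is smooth over $R$.

Now let $\mathcal D$ be either $\B_0\otimes R$ or $\B_0^b$, and let $Y$ be an object of the other. Since $\mathcal D$ is smooth, the proper $\mathcal D$-module $\hom(-,Y)$ is represented by some $Y'\in Tw^\pi\mathcal D$, with a morphism $Y'\to Y$. Modulo $t$, the object $Y$ belongs to $\mathcal D$, so the cone vanishes modulo $t$. The endomorphism ring of the cone is a finitely generated $R$-module on which $t$ is invertible. It vanishes by Nakayama's lemma. Hence each of the two subcategories split-generates the other.
\end{proof}

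\begin{proof}[Proof of Theorem \ref{thm:unique}]
Join $\B$ to $\B'$ as in Lemma \ref{lem:path}, and apply Proposition \ref{prop:local} at $t=0$ and at $t=1$. Let $K$ be a common extension of $\C((t))$ and $\C((t-1))$ over $\C(t)$. Comparing both ends with the generic fibre, we find that $(\B\otimes K)^{(c)}$ and $\B'\otimes K$ are Morita equivalent for some $c\in K^*$.

Such an equivalence can be presented by the following data: an $A_\infty$-category with finitely many objects and finite-dimensional morphism spaces; isomorphisms of two full subcategories with the given ones; and homotopy retractions exhibiting each object of either subcategory as a summand of a twisted complex over the other. These are countably many elements of $K$ satisfying polynomial equations over $\C$.

Together with $c^{\pm1}$, those elements generate a $\C$-algebra of countable dimension. Its quotient by a maximal ideal is a field of countable dimension over $\C$, hence is $\C$. Specialising the data gives $\B\sim\B'$.
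\end{proof}

\section{From the threefold to the singularity}\label{sec:geometry}

\subsection{Circle actions}

\begin{Proposition}\label{prop:circle}
Let $Z$ be a Gorenstein Fano threefold with a $\C^*$-action which is a limit of threefolds in the family $X$. Suppose its singularities are a point $p$ of type $f_a$, with $a$ as in Theorem \ref{thm:unique}, and at most one node $q$. Suppose the weights at $p$ are positive, and that the vanishing cycle $S$ of $q$, if present, has $\m(S)\ne\lambda$. Then $\K(X)$ is split-generated by the vanishing cycles of $p$, and these define a rigid completion of type $a$.
\end{Proposition}

\begin{proof}
Embed $Z$ by a multiple of $-K$ so that $S^1$ acts unitarily. In a small invariant ball about each singular point, $Z$ is a hypersurface in an invariant smooth fourfold. Choose semi-invariant equations $g_p,g_q$ for these hypersurfaces, of weights $d>0$ and $d'$. Fix an invariant cut-off function $\beta$, supported in the balls and equal to $1$ near $p$ and $q$.

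Add $\beta$ times a small holomorphic function to each local equation of $Z$, including those of the fourfolds. Unless the perturbation lies in a complex discriminant, the result is a smooth symplectic submanifold. These submanifolds therefore form a connected family. A nearby algebraic smoothing is given in the balls by a perturbation without cut-off, and is $C^1$-close to $Z$ elsewhere. So it is symplectically isotopic to a member of the family. By Moser's theorem, every member is $X$.

Let $X_{s,t}$ be the member defined by $g_p=s\beta$ and $g_q=t\beta$. It contains a Milnor fibre of $f_a$ and, disjoint from that, the sphere $S$. The loop in $t$ has monodromy $\tau_S$. By Morsification, the loop in $s$ has monodromy $\tau_{V_1}\cdots\tau_{V_r}$ for a distinguished basis $(V_i)$. The loop
\[
\vartheta\longmapsto e^{i\vartheta}X_{s,t}=X_{e^{id\vartheta}s,\ e^{id'\vartheta}t}
\]
is trivialised by the circle action. Hence $(\tau_{V_1}\cdots\tau_{V_r})^d=\tau_S^{-d'}\in\N$. Now apply Proposition \ref{prop:gen} and Lemma \ref{lem:milnor}.
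\end{proof}

For $Y_d$ there are degenerations with no node. When $d\le3$, take the cone
\begin{equation}\label{eq:cone}
Y_d^0=\{x_1^{a_1}+\dots+x_4^{a_4}=0\}
\end{equation}
in $\bP(1,1,1,2,3)$, $\bP(1,1,1,1,2)$ or $\bP^4$ respectively, with the exponents of \eqref{eq:W}. The group $\C^*$ scales $x_0$, and the vertex is the only singular point. When $d=4$, take
\begin{equation}\label{eq:Y4}
Y_4^0=\{x_0x_5+x_1x_4+x_2x_3=x_0x_4+x_1x_3+x_2^2=0\}\subset\bP^5,
\end{equation}
where $x_i$ has weight $5-i$. The second quadric is the only singular member of the pencil, so its vertex is the only singular point of $Y_4^0$. Setting $x_5=1$ and eliminating $x_0$ gives the local equation
\[
(x_1-x_2x_4)(x_3-x_4^2)+x_2^2-x_2x_4^3=0,
\]
of type $(6,2,2,2)$. Proposition \ref{prop:circle} applies to all four.

\subsection{Nodal threefolds}\label{sec:nodal}
The following construction covers the cases of \cite{KS,KuP} that we need, and allows an additional singular point. Let $Y'$ be a projective threefold with canonical Gorenstein singularities and $(-K)^3>0$. Suppose that $-K=H+jD$ with $j\in\{1,2\}$, where:
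\begin{itemize}
\item $H$ is nef, and $D$ is positive on curves of $H$-degree zero;
\item $D$ moves in a pencil whose base scheme is a smooth rational curve $\ell$ in the smooth locus, with $D\cdot\ell=-1$ and $H\cdot\ell=j$.
\end{itemize}
Then $\ell$ has normal bundle $\mathcal O(-1)^{\oplus2}$ and $K\cdot\ell=0$. Blow it up, with exceptional divisor $E$, so that $D-E$ becomes free. Any other irreducible curve $\Gamma$, with proper transform $\tilde\Gamma$, satisfies
\begin{equation}\label{eq:degree}
-K\cdot\Gamma=H\cdot\Gamma+j(D-E)\cdot\tilde\Gamma+jE\cdot\tilde\Gamma>0,
\end{equation}
and the three terms are non-negative.

By the base point free theorem, $Y'$ has an anticanonical model $Z$, obtained by contracting $\ell$ to a node $q$. By Kawamata--Viehweg vanishing, these models vary in flat families with $Y'$. If $Y'$ is smooth of Picard rank two, then $Z$ has a smoothing \cite{Na}, with the same degree and Picard group \cite{JR}. This smoothing is a Fano threefold of Picard rank one.

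\begin{Lemma}\label{lem:two}
If $Y'$ is smooth and $j=2$, the vanishing cycle of $q$ has $\m=0$.
\end{Lemma}

\begin{proof}
By \eqref{eq:degree} no line passes through $q$. Apply Lemma \ref{lem:discs}.
\end{proof}

Examples with $j=1$ arise as follows. Let $Y$ be a Fano threefold with $-K_Y=(m+1)H$. Take a pencil in $|mH|$ whose base scheme is a union $C\cup\ell$ of smooth curves in the smooth locus of $Y$. Require that $\ell$ is rational with $H\cdot\ell=1$, and that $C\cap\ell$ has length $m+1$. Put $Y'=Bl_CY$ and $D=mH-E_C$. Near a point of $C\cap\ell$ the base scheme is $\{u=vw=0\}$, with $C=\{u=v=0\}$. So the base scheme on $Y'$ is the proper transform of $\ell$, and the conditions above on $H$ and $D$ hold.

\begin{Lemma}\label{lem:one}
If $Y$ is smooth and $C\cap\ell$ is reduced, the vanishing cycle of $q$ has $|\m|\le m+1$.
\end{Lemma}

\begin{proof}
By \eqref{eq:degree}, a line through $q$ has $H$-degree zero. So it is one of the $m+1$ fibres of $E_C\to C$ over $C\cap\ell$. Such a fibre has normal bundle $\mathcal O\oplus\mathcal O(-1)$ in $Y'$, with its section tangent to $E_C$. The curve $\ell$ is transverse to $E_C$. Blowing up $\ell$ therefore destroys this section and leaves normal bundle $\mathcal O(-1)^{\oplus2}$. Apply Lemma \ref{lem:discs}.
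\end{proof}

\subsection{Degrees 10, 14, 16 and 18}

\begin{Proposition}\label{prop:even}
The hypotheses of Proposition \ref{prop:circle} hold for $X_{10}$, $X_{14}$, $X_{18}$ and $X_{16}$, with $a=(4,4,4,2)$, $(3,3,3,3)$, $(6,2,2,2)$ and $(7,2,2,2)$ respectively.
\end{Proposition}

\begin{proof}
For $X_{4d+2}$, take $Y=Y_d^0$ and $m=1$. We need an invariant codimension two linear section $C\cup\ell$ which misses the singular point, with $C$ rational of degree $d-1$.
\begin{itemize}
\item For $d=2$, take the preimage of a bitangent with distinct points of contact to the Fermat quartic curve, inside $\{x_0=0\}$.
\item For $d=3$, take a general plane section through a projective line on the cubic surface $\{x_0=0\}$.
\item For $d=4$, take $\{x_0=x_5=0\}$. It is the union of $\{x_1=x_2=0\}$ and the twisted cubic $[x_1:x_2:x_3:x_4]=[1:u:-u^2:u^3]$.
\end{itemize}
The blow-up has $(-K)^3=8d-4(d-1)-2=4d+2$. Its anticanonical model $Z$ inherits the $\C^*$-action and the singular point of $Y_d^0$.

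We can deform to the situation of Lemma \ref{lem:one}, keeping the node. For $d=2,3$, add a multiple of $x_0^{a_0}$ to \eqref{eq:cone}. For $d=4$, replace \eqref{eq:Y4} by a general pair of quadrics containing $C$. The subsequent smoothing has Picard rank one and degree $4d+2$, so it is $X_{4d+2}$. The vanishing cycle of the node has $|\m|\le2<|\lambda|$.

For $X_{16}$, consider the $\bP^3$-bundle over $\bP^1_{[x:y]}$ whose fibre coordinates $e_1,e_2$ have class $L$ and whose fibre coordinates $e_3,e_4$ have class $L-H$. Here $H$ is the class of a fibre, so $L^4=2$ and $L^3H=1$. Let
\[
Y'=\{xe_1^2+ye_2^2+y^2e_1e_3+x^3e_3e_4=0\}\in|2L+H|.
\]
Then $-K=2L-H$ and $(-K)^3=16$. Take $D=L-H$ and $j=2$. The base curve $\ell=\{e_3=e_4=xe_1^2+ye_2^2=0\}$ is smooth and rational, with $H\cdot\ell=2$ and $D\cdot\ell=-1$.

The discriminant of this quadric bundle is $x^7y$, and the singular fibres have corank one. So the only singular point of $Y'$ is the vertex of the fibre $x=0$. In the chart $y=e_4=1$, with $u=e_1+x^3$, the equation is
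\[
u(e_3+xu-2x^4)+e_2^2+x^7=0,
\]
of type $(7,2,2,2)$. Giving $(x,y,e_1,e_2,e_3,e_4)$ the weights $(2,0,6,7,8,0)$ defines the required action.

A general member of the ample system $|2L+H|$ is smooth of Picard rank two, and its anticanonical class is primitive. So the smoothing of its anticanonical model is $X_{16}$. By Lemma \ref{lem:two}, the vanishing cycle of the node has $\m=0\ne\lambda$.
\end{proof}

\subsection{Degree 12}
Here the relation comes from the mapping class group $\Gamma_7$. Let $\mathcal M$ be the moduli space of genus $7$ curves without automorphisms, so that $\pi_1\mathcal M=\Gamma_7$. Let $\mathcal T\subset\mathcal M$ be the irreducible divisor of curves with a $g^1_4$. We use three facts.

\begin{enumerate}
\item[(M1)] The moduli of threefolds $X_{12}$ are those of genus $7$ curves $C$ with no $g^1_4$, and the intermediate Jacobian is $J(C)$. Automorphisms of the threefold act faithfully on $C$. In particular $\mathcal M\setminus\mathcal T$ carries a universal family of threefolds \cite[\S8]{Mu01}, \cite{KPS,IKTT}.
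\item[(M2)] The surface of conics in the threefold is $\Sym^2C$. Up to sign and translation, its Abel--Jacobi map is the usual embedding in $J(C)$ \cite{Ku05,IM}.
\item[(M3)] A general $C\in\mathcal T$ embeds in $\bP^3$ as the residual curve to a $4$-secant line $\ell$ in an intersection of two cubics \cite[Table 1]{Mu95}, \cite{KuP}.
\end{enumerate}

Apply Section \ref{sec:nodal} to (M3), with $Y=\bP^3$ and $m=3$. We obtain a nodal threefold $Z_C$ of degree $64-64+12=12$, which smooths to $X_{12}$. By Lemma \ref{lem:one} its vanishing cycle $S$ has $|\m(S)|\le4<|\lambda|$, so $\tau_S\in\N$.

\begin{Lemma}\label{lem:meridian}
The monodromy of the universal family about $\mathcal T$ is $\tau_S$. Hence monodromy defines a homomorphism $\Psi:\Gamma_7\to\pi_0\Symp(X_{12})/\N$.
\end{Lemma}

\begin{proof}
Let $C\in\mathcal T$ be general. A vector field on $Z=Z_C$ lifts to $Bl_C\bP^3$, and so vanishes. The Kuranishi family of $Z$ is therefore universal. Its base $T$ is smooth of dimension $18$, and the nodal fibres form a smooth divisor $T_0$, cut out by the smoothing parameter of the node \cite{Na}.

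The node is not factorial, so $S$ is null-homologous. The intermediate Jacobians therefore extend over $T_0$, with central fibre $J(C)$. This gives a holomorphic map $\pi:T\to\mathcal M$ with $\pi^{-1}(\mathcal T)=T_0$, and $T_0$ dominates $\mathcal T$. As $C$ is general, $\pi$ has the local form $(t,v)\mapsto(t^r,v)$. We must show that $r=1$.

Restrict to a general transverse disc, with fibres $Z_t$ and curves $C_t$, and let $\omega^r=1$. By (M1) there are isomorphisms $\phi_t:Z_t\to Z_{\omega t}$, holomorphic in $t\ne0$. We claim that $\phi_t\to\mathrm{id}$ as $t\to0$.

A general chord of $C$ gives a conic in the smooth locus of $Z$. These conics cover $Z$, so they have trivial normal bundle and deform to $Z_t$. For a relatively compact open set $O\subset\Sym^2C$ of such chords, we thus obtain maps $j_t:O\to\Sym^2C_t$. By (M2) and continuity of Abel--Jacobi maps, any limit of the $j_t$ agrees with the inclusion up to sign and translation in $J(C)$. That symmetry preserves $\Sym^2C$, which has no automorphisms since $C$ has none. So $j_t$ converges to the inclusion.

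Likewise $\phi_t$ induces the identity on $\Sym^2C_t=\Sym^2C_{\omega t}$. It therefore moves each of these conics by a distance tending to zero. A general point $z\in Z$ is the only common point of two such conics, and the evaluation map of the family of conics is \'etale over $z$. Hence $z_t\to z$ implies $\phi_t(z_t)\to z$. In a pluri-anticanonical embedding $\phi_t$ is linear, and applying this to a projective frame proves the claim.

Thus $\phi_t$ extends over $t=0$ by the identity. Universality forces $\omega=1$.
\end{proof}

\begin{Proposition}\label{prop:twelve}
The category $\K(X_{12})$ is rigid and is split-generated by an $A_{14}$-chain.
\end{Proposition}

\begin{proof}
Vary $C$ in the system $|3H-\ell|$ on a general cubic surface containing $\ell$. This system contains $|H|+|H|+|H-\ell|$, where the last summand is a free pencil. It therefore realises arbitrary $1$-jets at two general points. It also realises arbitrary $2$-jets, and a cubic term, at one general point. By Bertini's theorem it contains irreducible curves whose only singularities are two nodes, or one cusp, away from $\ell$, and it deforms those singularities versally.

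Blowing up a curve with planar singularity $g(x,y)=0$ produces the singularity $uv=g(x,y)$. So $Z_C$ acquires two further nodes, or an $A_2$ point. Smooth $q$ as in the proof of Proposition \ref{prop:circle}. A small loop in the linear system with monodromy a Dehn twist $t_\gamma$ on $C$ then has monodromy $\tau_V$ on $X_{12}$, up to a power of $\tau_S$. Here $V$ is the corresponding vanishing cycle. We obtain two model pairs of curves whose twists are taken by $\Psi$ to twists in spheres:
\begin{itemize}
\item disjoint curves with connected complement, whose spheres are disjoint;
\item curves meeting once, whose spheres meet transversely once.
\end{itemize}

Let $\gamma_1,\dots,\gamma_{14}$ be a standard chain in $\Sigma_7$. Conjugating the second model gives spheres $V_i$ with $\Psi(t_{\gamma_i})=\tau_{V_i}$, each meeting some other sphere transversely once. Every pair $(\gamma_i,\gamma_j)$ is the image of a model pair under a mapping class. Transport the model spheres by that class. By Lemma \ref{lem:twist} the resulting spheres are isomorphic to $V_i$ and $V_j$ up to shift. So the $V_i$ form an $A_{14}$-chain.

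The chain relation $(t_{\gamma_1}\cdots t_{\gamma_{14}})^{30}=1$ gives $(\tau_{V_1}\cdots\tau_{V_{14}})^{30}\in\N$. Now apply Proposition \ref{prop:gen}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Curves whose twists satisfy a positive relation split-generate $\F(\Sigma_g)$ \cite[Lemma 6.4]{Se11}. This applies to the standard chains $A_5\subset\Sigma_2$, $A_6\subset\Sigma_3$ and $A_{14}\subset\Sigma_7$. Combine this with Lemmas \ref{lem:models} and \ref{lem:chain} and Propositions \ref{prop:circle}, \ref{prop:even} and \ref{prop:twelve}. Each category below is then Morita equivalent to a rigid completion of the indicated type.
\[
\begin{array}{c|l}
a&\text{categories}\\ \hline
(15,2,2,2)&\K(X_{12}),\ \F(\Sigma_7)\\
(7,2,2,2)&\K(X_{16}),\ \F(\Sigma_3)\\
(6,2,2,2)&\K(X_{18}),\ \K(Y_4),\ \F(\Sigma_2)\\
(3,3,3,3)&\K(X_{14}),\ \K(Y_3),\ \MF_3\\
(4,4,4,2)&\K(X_{10}),\ \K(Y_2),\ \MF_2\\
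(6,6,3,2)&\K(Y_1),\ \MF_1
\end{array}
\]
Theorem \ref{thm:unique} identifies the categories in each row. The statements about generation and the closed-open map are part of Proposition \ref{prop:gen}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BP} A.~Bayer and A.~Perry, \emph{Kuznetsov's Fano threefold conjecture via K3 categories and enhanced group actions}, arXiv:2202.04195.
\bibitem{BBS} C.~B\"ohning, H.-C.~Graf von Bothmer and Z.~Su'a, \emph{Naive atoms of blowups: examples}, arXiv:2606.17884.
\bibitem{Dy} T.~Dyckerhoff, \emph{Compact generators in categories of matrix factorizations}, Duke Math. J. 159 (2011).
\bibitem{Ef1} A.~Efimov, \emph{Homological mirror symmetry for curves of higher genus}, Adv. Math. 230 (2012).
\bibitem{Ef2} A.~Efimov, \emph{Cyclic homology of categories of matrix factorizations}, IMRN (2018).
\bibitem{FU} M.~Futaki and K.~Ueda, \emph{Homological mirror symmetry for Brieskorn--Pham singularities}, Selecta Math. 17 (2011).
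\bibitem{Ga} S.~Ganatra, \emph{Automatically generating Fukaya categories and computing quantum cohomology}, arXiv:1605.07702.
\bibitem{Go} V.~Golyshev, \emph{Classification problems and mirror duality}, LMS Lecture Notes 338 (2007).
\bibitem{IM} A.~Iliev and D.~Markushevich, \emph{Parametrization of Sing\,$\Theta$ for a Fano 3-fold of genus 7 by moduli of vector bundles}, arXiv:math/0403122.
\bibitem{IoP} E.~Ionel and T.~Parker, \emph{The symplectic sum formula for Gromov--Witten invariants}, Ann. of Math. 159 (2004).
\bibitem{IP} V.~Iskovskikh and Yu.~Prokhorov, \emph{Fano varieties}, Encyclopaedia Math. Sci. 47, Springer, 1999.
\bibitem{IKTT} T.~Ito, A.~Kanemitsu, T.~Takamatsu and Y.~Tanaka, \emph{Arithmetic finiteness of Mukai varieties of genus 7}, arXiv:2409.20046.
\bibitem{JR} P.~Jahnke and I.~Radloff, \emph{Terminal Fano threefolds and their smoothings}, Math. Z. 269 (2011).
\bibitem{KKOY} A.~Kapustin, L.~Katzarkov, D.~Orlov and M.~Yotov, \emph{Homological mirror symmetry for manifolds of general type}, Cent. Eur. J. Math. 7 (2009).
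\bibitem{KKPY} L.~Katzarkov, M.~Kontsevich, T.~Pantev and T.~Y.~Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.
\bibitem{KP} L.~Katzarkov and V.~Przyjalkowski, \emph{Generalized homological mirror symmetry and cubics}, Proc. Steklov Inst. Math. 264 (2009).
\bibitem{Ku05} A.~Kuznetsov, \emph{Derived categories of the Fano threefolds $V_{12}$}, Math. Notes 78 (2005).
\bibitem{Ku06} A.~Kuznetsov, \emph{Hyperplane sections and derived categories}, Izv. Math. 70 (2006).
\bibitem{Ku09} A.~Kuznetsov, \emph{Derived categories of Fano threefolds}, Proc. Steklov Inst. Math. 264 (2009).
\bibitem{KuP} A.~Kuznetsov and Yu.~Prokhorov, \emph{1-nodal Fano threefolds with Picard number 1}, Izv. Math. 89 (2025).
\bibitem{KPS} A.~Kuznetsov, Yu.~Prokhorov and C.~Shramov, \emph{Hilbert schemes of lines and conics and automorphism groups of Fano threefolds}, Jpn. J. Math. 13 (2018).
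\bibitem{KS} A.~Kuznetsov and E.~Shinder, \emph{Derived categories of Fano threefolds and degenerations}, arXiv:2305.17213.
\bibitem{LU} Y.~Lekili and K.~Ueda, \emph{Homological mirror symmetry for Milnor fibers via moduli of $A_\infty$-structures}, J. Topol. 15 (2022).
\bibitem{LR} A.-M.~Li and Y.~Ruan, \emph{Symplectic surgery and Gromov--Witten invariants of Calabi--Yau 3-folds}, Invent. Math. 145 (2001).
\bibitem{MW} C.~Y.~Mak and W.~Wu, \emph{Dehn twist exact sequences through Lagrangian cobordism}, Compos. Math. 154 (2018).
\bibitem{MWW} S.~Ma'u, K.~Wehrheim and C.~Woodward, \emph{$A_\infty$ functors for Lagrangian correspondences}, Selecta Math. 24 (2018).
\bibitem{Mu95} S.~Mukai, \emph{Curves and symmetric spaces, I}, Amer. J. Math. 117 (1995).
\bibitem{Mu01} S.~Mukai, \emph{Non-abelian Brill--Noether theory and Fano 3-folds}, arXiv:alg-geom/9704015.
\bibitem{Na} Y.~Namikawa, \emph{Smoothing Fano 3-folds}, J. Algebraic Geom. 6 (1997).
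\bibitem{PV} A.~Polishchuk and A.~Vaintrob, \emph{Chern characters and Hirzebruch--Riemann--Roch formula for matrix factorizations}, Duke Math. J. 161 (2012).
\bibitem{Pr} V.~Przyjalkowski, \emph{Gromov--Witten invariants of Fano threefolds of genera 6 and 8}, Sb. Math. 198 (2007).
\bibitem{Sa} F.~Sanda, \emph{Computation of quantum cohomology from Fukaya categories}, IMRN (2021).
\bibitem{Se11} P.~Seidel, \emph{Homological mirror symmetry for the genus two curve}, J. Algebraic Geom. 20 (2011).
\bibitem{Se17} P.~Seidel, \emph{Fukaya $A_\infty$-structures associated to Lefschetz fibrations. II}, Progr. Math. 324 (2017).
\bibitem{Sh} N.~Sheridan, \emph{On the Fukaya category of a Fano hypersurface in projective space}, Publ. Math. IH\'ES 124 (2016).
\bibitem{Sm} I.~Smith, \emph{Floer cohomology and pencils of quadrics}, Invent. Math. 189 (2012).
\bibitem{WW} K.~Wehrheim and C.~Woodward, \emph{Exact triangle for fibered Dehn twists}, arXiv:1503.07614.
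\bibitem{Zh} S.~Zhang, \emph{Bridgeland moduli spaces for Gushel--Mukai threefolds and Kuznetsov's Fano threefold conjecture}, arXiv:2012.12193.
\end{thebibliography}

\end{document}
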